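# Non-vanishing of central $L$-values of arbitrary degree under twists of fixed order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(s,\Pi)$ be the $L$-function of a unitary cohomological cuspidal representation of $\mathrm{GL}_{2n}/\mathbb Q$ of symplectic type, or of an essentially self-dual such representation of $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$ with interlacing weights. Suppose $L(\frac12,\Pi)\neq0$. We prove that, for all but finitely many integers $d$, there are $\gg X/\log X$ Dirichlet characters $\chi$ of order $d$ and conductor at most $X$ with $L(\frac12,\Pi\otimes\chi)\ne0$. No ordinarity or large-image hypothesis is needed. We also treat quadratic twists, and we obtain unconditional results for all odd symmetric powers of Ramanujan's $\Delta$. The proof transfers to modular symbols the congruence modulo $\ell-1$ that underlies tame norm relations for special cycles.

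## 1. Introduction

Let $L(s,\Pi)$ be an automorphic $L$-function over $\mathbb Q$ (finite part), with centre $s=\frac12$. For $d\ge2$ put
$$N_d(\Pi,X)=\#\{\chi \text{ primitive of order } d:\ \operatorname{cond}\chi\le X,\ L(\tfrac12,\Pi\otimes\chi)\neq0\}.$$
One expects $N_d(\Pi,X)\to\infty$ unless root numbers force vanishing; see [DFK] for elliptic curves. For prime $d$ the whole family has $\asymp X$ members.

### 1.1. Previous results

*Degrees two and three.* Quadratic twists can be treated analytically; see [FH] and [KL].

*Modular forms, general $d$.* Fearnley, Kisilevsky and Kuwata [FKK] used congruences to treat elliptic curves of analytic rank zero and large primes $d$. Kriz and Nordentoft [KN] greatly extended this with their horizontal $p$-adic $L$-functions. Fischer and Nordentoft [FN] treat any product of $L$-functions of even-weight newforms with non-zero central values. They prove $N_d\gg X/(\log X)^{1-\delta}$ whenever $d$ has a sufficiently large prime factor. They also set up a higher-rank formalism, conditional on rationality assumptions for the twisted values, and suggest that it should apply to $\mathrm{GL}_{2n}$.

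*Cuspidal representations of $\mathrm{GL}_N$, $N\geq 4$.* For fixed order, the general results are far from the centre. They require $\Re s>1-1/N$ for quadratic twists [CFH], and $\Re s>\max(4/5,1-1/N)$ for cubic twists [GM]. At the centre there are infinitely many non-vanishing twists for $N=4$ (Radziwiłł–Yang [RY]). The same holds for ordinary symplectic representations with at least two critical points (Dimitrov–Januszewski–Raghuram [DJR]; see [Jan] for Rankin–Selberg products). These theorems do not bound the order of $\chi$.

To my knowledge it was not known, for example, that there is any $d$ with $N_d(\mathrm{Sym}^3\Delta,X)\to\infty$.

### 1.2. New results

Call a cuspidal representation $\pi$ of $\mathrm{GL}_m(\mathbb A)$ *cohomological of weight $\mu$* if it is unitary and $\pi_\infty\otimes V_\mu^\vee$ has non-zero relative Lie algebra cohomology. Then $\mu_i=-\mu_{m+1-i}$. We consider two types of $\Pi$, for any $n\geq1$.

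* **(S)** $\Pi$ is cohomological on $\mathrm{GL}_{2n}$ and has a Shalika model with respect to a finite-order character $\eta$, where $\eta^n$ is the central character. Equivalently, the partial $L$-function of $\Lambda^2\Pi\otimes\eta^{-1}$ has a pole at $1$. We take the standard $L$-function.
* **(RS)** $\Pi=\pi\boxtimes\pi'$ on $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$. Both factors are cohomological and self-dual up to twist, and $\mu_1\ge\mu_1'\ge\mu_2\ge\dots\ge\mu'_n\ge\mu_{n+1}$. We take the Rankin–Selberg $L$-function.

Let $\mathcal C$ be the class of finite formal sums of such $\Pi$, with $L$-functions multiplied. Thus our theorems include simultaneous non-vanishing. The class is stable under Dirichlet twists. By [NT] it contains $\mathrm{Sym}^rf$ for every odd $r$ and every non-CM newform $f$ of even weight. We write $N$ for the degree of $L(s,\Pi)$. Implied constants may depend on everything except $X$.

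**Theorem A.** *Let $\Pi\in\mathcal C$ with $L(\frac12,\Pi)\ne0$. For all but finitely many integers $d$,*
$$N_d(\Pi,X)\gg X/\log X .$$
*For these $d$, apart from the powers of finitely many primes, $N_d(\Pi,X)\gg X/(\log X)^{1-\delta}$ for some $\delta=\delta_{\Pi,d}>0$. The conductors may be required to be prime to any given integer.*

This is new even for general newforms, where the set of $d$ left open by [KN, FN] is infinite.

At an unramified prime $\ell$, define the polynomial $P_\ell$ by $L(s,\Pi_\ell)^{-1}=P_\ell(\ell^{1/2-s})$. The coefficients of all the $P_\ell$ lie in one number field [Clo]. For each prime $p$ fix any embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$, with valuation $v_p(p)=1$. Let $\delta(\Pi,p^m)$ be the relative density, among primes $\ell\equiv1\pmod{p^m}$, of those with $v_p(P_\ell(1))=0$.

**Theorem B.** *Let $\Pi\in\mathcal C$ with $L(\frac12,\Pi)\neq0$.*

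1. *Let $p$ be a prime, possibly $2$. Suppose that one unramified prime $\ell\equiv1\pmod p$ has $v_p(P_\ell(1))=0$. Then $\delta(\Pi,p)>0$ and $N_p(\Pi,X)\gg X/(\log X)^{1-\delta(\Pi,p)}$. For every multiple $d$ of $p$, $N_d(\Pi,X)\gg X/(\log X)^{1-\delta}$ for some $\delta>0$.*
2. *For all sufficiently large $p$ this hypothesis holds. Moreover $L(\frac12,\Pi\otimes\chi)\ne0$ for every $\chi$ of $p$-power order that is ramified only at primes $\ell\ne p$ with $v_p(P_\ell(1))=0$.*

**Corollary C.** *Let $\Pi\in\mathcal C$. Suppose $L(\frac12,\Pi\otimes\chi_0)\ne0$ for one Dirichlet character $\chi_0$, of order $d_0$.*

1. *$N_d(\Pi,X)\gg X/\log X$ for all but finitely many multiples $d$ of $d_0$.*
2. *For each $\epsilon>0$ there is a Dirichlet character $\psi$ such that $N_d(\Pi\otimes\psi,X)\gg X/(\log X)^{\epsilon}$ for every $d\ge2$.*

The character $\chi_0$ is known to exist in the following cases, so there Corollary C is unconditional.

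* $\Pi$ is of type (S) on $\mathrm{GL}_4$, by [RY, Theorem 1]. This includes $\mathrm{Sym}^3E$ for every non-CM elliptic curve $E/\mathbb Q$.
* $\Pi$ is of type (S), $\mu_n>\mu_{n+1}$, and $\Pi$ is unramified and ordinary at some prime $p_0$. By [DJR, Theorem A], all but finitely many $\chi_0$ of $p_0$-power conductor work.

The form $\Delta$ is ordinary at $11$. Hence **for every odd $r$ there is an $a$ such that, for every multiple $d$ of $11^a$, infinitely many $\chi$ of order $d$ satisfy $L(\frac12,\mathrm{Sym}^r\Delta\otimes\chi)\ne0$.** Also, on every $\mathrm{GL}_{2n}$, a suitable twist of $\mathrm{Sym}^{2n-1}\Delta$ has $\gg X/(\log X)^\epsilon$ non-vanishing quadratic twists.

The method does not produce the first non-vanishing twist, and I give no bound for the exceptional set in Theorem A.

### 1.3. Method

Boumasmoud [Bou] obtains tame norm relations for unitary Gan–Gross–Prasad cycles from a local congruence. The Hecke polynomial, applied to the basic vector, vanishes modulo $\ell-1$, as one sees by counting torus orbits. We apply this idea to the real-analytic cycles that compute central $L$-values. It gives integral Mazur–Tate elements in every rank (§3). We never compute a ramified zeta integral, because we only need that a non-zero period forces a non-zero $L$-value.

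Periods require a version of the congruence weighted by volumes. Local statements of this kind were proved for Euler systems in [GS, LS, CFL], and §2 gives short self-contained proofs.

Two further ingredients remove all hypotheses on Galois images. Section 4 finds primes with unit Euler factor for all large $p$. Proposition 5.2 treats large powers of the remaining primes $p$, where no such Euler factors exist. Proposition 5.1 and Lemma 5.3 follow the strategy of [KN].

## 2. A congruence modulo $\ell-1$

We attach groups $H\subset G$ and characters $\nu,\nu'$ of $H$ to the two types.

* (RS): $G=\mathrm{GL}_{n+1}\times\mathrm{GL}_n$ and $H=\mathrm{GL}_n$, embedded by $h\mapsto(\operatorname{diag}(h,1),h)$. Put $\nu=\det$, $\nu'=1$ and $\eta=1$.
* (S): $G=\mathrm{GL}_{2n}$ and $H=\mathrm{GL}_n\times\mathrm{GL}_n$. Put $\nu(h)=\det h_1/\det h_2$ and $\nu'(h)=\det h_2$.

In this section $G$ and $H$ denote the groups of $\mathbb Q_\ell$-points, $K=G(\mathbb Z_\ell)$, $\operatorname{vol}(H\cap K)=1$, and $v$ is the $\ell$-adic valuation.

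Let $V$ be a $\mathbb Q_\ell$-vector space of dimension $m$. We view its spherical Hecke algebra $\mathcal H(V)$ as the commutative algebra of $\mathrm{GL}(V)$-invariant kernels $f(\Lambda,\Lambda')$ on pairs of lattices, supported on finitely many orbits, under composition. Let $T_i(\Lambda,\Lambda')=1$ if $\ell\Lambda\subset\Lambda'\subset\Lambda$ and $[\Lambda:\Lambda']=\ell^i$, and $0$ otherwise. After choosing a basis, put $v(g\mathbb Z_\ell^m)=v(\det g)$.

Introduce formal roots $x_1,\dots,x_m$ whose $i$-th elementary symmetric function is $\ell^{i(i-1)/2}T_i$. On an unramified representation with Satake parameters $\alpha_i$ they specialize to $\ell^{(m-1)/2}\alpha_i$. In case (RS), write $y_j$ for the roots of the second factor. Define
$$\mathbf P(z)=\prod_{i,j}(1-\ell^{-n}x_iy_jz)\quad\text{(RS)},\qquad \mathbf P(z)=\prod_i(1-\ell^{-n}x_iz)\quad\text{(S)}.$$
Its coefficients lie in the Hecke algebra of $G$ over $\mathbb Z[1/\ell]$. It acts on $\Pi_\ell^K$ by $P_\ell(z)$.

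Let $R=\mathbb Z[1/\ell][z^{\pm1},u^{\pm1}]$. For $g\in G$ put
$$a_g=\sum_{h\in H/(H\cap K)}z^{v(\nu(h))}u^{v(\nu'(h))}\,\mathbf P(z)(h^{-1}g)\in R .$$
Also put
$$U_g=H\cap gKg^{-1},\qquad U_g^1=\{h\in U_g:\nu(h)\equiv1 \bmod \ell\},\qquad e_g=[U_g:U^1_g].$$
The index $e_g$ divides $\ell-1$.

**Proposition 2.1.** *If $e_g>1$, then $a_g\in(\ell-1)R$. Hence $b_g:=a_g/e_g$ lies in $R$ for every $g$.*

We work over $R/(\ell-1)$, where $\ell=1$ and $\sum_i T_it^i=\prod_i(1+x_it)$.

*Proof in case (RS).* Write $W=\mathbb Q_\ell^n$ and $V=W\oplus\mathbb Q_\ell w$. The coset $gK$ is a pair of lattices $L\subset V$, $L'\subset W$, and
$$a_g=\sum_{\Lambda\subset W}z^{v(\Lambda)}\,\mathbf P(z)\big((\Lambda\oplus\mathbb Z_\ell w,\Lambda),(L,L')\big).\tag{1}$$

*Step 1: a torus in the stabilizer.* Choose $h\in U_g$ with $\det h\not\equiv1\pmod\ell$. By Hensel's lemma its characteristic polynomial on $W$ is a product $f_0f_1$ of monic polynomials over $\mathbb Z_\ell$, with $f_0(1)$ a unit and $f_1\equiv(t-1)^{n-m}$. Here $m=\deg f_0\ge1$.

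The polynomials $f_0$ and $(t-1)f_1$ generate the unit ideal of $\mathbb Z_\ell[t]$. Put $W_i=\ker f_i(h)\subset W$ and $V_1=W_1\oplus\mathbb Q_\ell w$. The projector $\varepsilon$ of $V$ onto $W_0$ along $V_1$ is then an integral polynomial in $\operatorname{diag}(h,1)$. So $\varepsilon$ preserves both $L$ and $L'$.

Call a lattice *split* if it is $\varepsilon$-stable. The group $\mu_{\ell-1}\subset\mathbb Z_\ell^\times$ embeds in $U_g$ by $a\mapsto a\varepsilon+1-\varepsilon$. It fixes every split lattice. It acts freely on the other lattices, since $a-1$ is a unit for $a\neq1$. The summand in (1) is invariant under this action. So modulo $\ell-1$ only the split lattices $\Lambda=\Lambda_0\oplus\Lambda_1$ contribute.

*Step 2: restriction to split lattices.* Apply the same orbit count to the middle lattice in a composition of kernels. It shows that restriction to split lattices defines ring homomorphisms modulo $\ell-1$,
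$$\mathcal H(V)\to\mathcal H(W_0)\otimes\mathcal H(V_1),\qquad \mathcal H(W)\to\mathcal H(W_0)\otimes\mathcal H(W_1).$$
These are Brauer homomorphisms in the sense of [TV]. Each sends $\sum T_it^i$ to $(\sum T_it^i)\otimes(\sum T_it^i)$.

Hence $\mathbf P(z)$ restricts to a product $\mathbf P_0\mathbf Q$, where
$$\mathbf P_0=\prod_{i,j\le m}(1-x_iy_jz)\in(\mathcal H(W_0)\otimes\mathcal H(W_0))[z].$$
Expand the composition $\mathbf P_0\mathbf Q$ in (1) and sum first over $\Lambda_0$. It then suffices to show that, for all lattices $J,J'\subset W_0$,
$$\sum_{\Lambda_0\subset W_0}z^{v(\Lambda_0)}\,\mathbf P_0\big((\Lambda_0,\Lambda_0),(J,J')\big)=0.\tag{2}$$

*Step 3: the diagonal block.* Suppose the kernel $f(\Lambda_0,J)$ is supported on $v(J)-v(\Lambda_0)=k$. Then
$$\sum_{\Lambda_0}z^{v(\Lambda_0)}f(\Lambda_0,J)f'(\Lambda_0,J')=z^{v(J)}\,(z^{-k}f^{\mathrm t}f')(J,J'),$$
where $f^{\mathrm t}$ is the transposed kernel. The map $\vartheta(f\otimes f')=z^{-k}f^{\mathrm t}f'$ is a ring homomorphism, because $\mathcal H(W_0)$ is commutative and graded by $k$.

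Since $T_i^{\mathrm t}=T_{m-i}T_m^{-1}$, the map $\vartheta$ is the substitution $x_i\mapsto(zy_i)^{-1}$ on symmetric functions. Therefore
$$\vartheta(\mathbf P_0)=\prod_{i,j\le m}(1-y_j/y_i)=0,$$
because $m\ge1$. This proves (2). ∎

*Proof in case (S).* Write $\mathbb Q_\ell^{2n}=W_1\oplus W_2$ and $L=g\mathbb Z_\ell^{2n}$. Let $L_j=L\cap W_j$, and let $L^j$ be the projection of $L$ to $W_j$.

We have $\mathbf P(z)\equiv\sum(-z)^iT_i$. A lattice $\Lambda_1\oplus\Lambda_2$ contributes to $a_g$ exactly when $L^j\subset\Lambda_j\subset\ell^{-1}L_j$ for $j=1,2$. It does so through the term $i=v(L)-v(\Lambda_1)-v(\Lambda_2)$. Thus
$$a_g\equiv(-z)^{v(L)}\Big(\sum_{\Lambda_1}(-1)^{v(\Lambda_1)}\Big)\Big(\sum_{\Lambda_2}(-uz^{-2})^{v(\Lambda_2)}\Big).$$
We may assume that both sums are non-empty, so that $\ell L^j\subset L_j$. Then
$$L^1/L_1\cong L/(L_1\oplus L_2)\cong L^2/L_2$$
are $U_g$-equivariant isomorphisms of $\mathbb F_\ell$-vector spaces, of some dimension $r\le n$.

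If $r=n$, then $L_j=\ell L^j$. So $\det h_1\equiv\det h_2\pmod \ell$ on $U_g$, contrary to $e_g>1$. Hence $r<n$. The first sum runs over the subspaces of $\ell^{-1}L_1/L^1\cong\mathbb F_\ell^{n-r}$. Gaussian binomial coefficients reduce to ordinary ones modulo $\ell-1$, so this sum is congruent to $\pm(1-1)^{n-r}=0$. ∎

Fix representatives $g$ for $H\backslash G/K$. Only finitely many have $b_g\ne0$.

**Corollary 2.2.** *Let $z,u\in\mathbb C^\times$ and $\psi(h)=z^{v(\nu(h))}u^{v(\nu'(h))}$. Let $\mathcal P$ be a linear form on $\Pi_\ell$ with $\mathcal P\circ h=\psi(h)^{-1}\mathcal P$ for $h\in H$. For $\varphi\in\Pi_\ell^K$,*
$$\sum_g b_g(z,u)\,\frac{\mathcal P(g\varphi)}{\operatorname{vol}(U_g^1)}=P_\ell(z)\,\mathcal P(\varphi).\tag{3}$$

*Proof.* The right side is
$$\mathcal P(\mathbf P(z)\varphi)=\sum_g\mathcal P(g\varphi)\sum_{h\in H/U_g}\mathbf P(z)(hg)\psi(h)^{-1}.$$
Write the inner sum as an integral over $H$ and substitute $h\mapsto h^{-1}$. It becomes $a_g/\operatorname{vol}(U_g)=b_g/\operatorname{vol}(U_g^1)$. ∎

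## 3. Mazur–Tate elements

For squarefree $M$ put
$$\Gamma_M=\mathbb A^\times\Big/\ \mathbb Q^\times\mathbb R_{>0}\prod_{\ell\nmid M}\mathbb Z_\ell^\times\prod_{\ell\mid M}(1+\ell\mathbb Z_\ell)\ \cong\ \prod_{\ell\mid M}\mathbb F_\ell^\times .$$
Its characters are the Dirichlet characters of conductor dividing $M$. For any prime $\ell$, including $\ell\mid M$, let $\sigma_\ell\in\Gamma_M$ be the image of $\ell\in\mathbb Q_\ell^\times$. These elements are compatible as $M$ varies.

**Theorem 3.1.** *Let $\Pi\in\mathcal C$ with $L(\frac12,\Pi)\ne0$. There are a number field $E$, a finite set $S$ of primes containing the ramified ones, and elements $\theta_M\in\mathcal O_E[1/M][\Gamma_M]$ for squarefree $M$ prime to $S$, such that:*

1. *$\theta_1\neq0$;*
2. *for $\ell\notin S$ and $\ell\nmid M$, the image of $\theta_{M\ell}$ in $E[\Gamma_M]$ is $P_\ell(\sigma_\ell)\theta_M$;*
3. *if $\chi(\theta_M)\ne0$, then $L(\frac12,\Pi\otimes\chi)\neq0$.*

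For a formal sum we multiply the elements attached to the summands. So assume that $\Pi$ is of type (S) or (RS).

### 3.1. Standard facts on periods

Let $A$ be the group of positive real scalars in case (S), and let $A=1$ in case (RS). For a cusp form $\varphi\in\Pi$ and a Dirichlet character $\chi$, the period
$$\mathcal P_\chi(\varphi)=\int_{AH(\mathbb Q)\backslash H(\mathbb A)}\varphi(h)\,\chi(\nu(h))\,\eta(\nu'(h))^{-1}\,dh$$
converges absolutely.

Let $C\subset G(\mathbb R)$ be the product of the groups $\mathrm{SO}(m)\mathbb R_{>0}$ over the factors $\mathrm{GL}_m$ of $G$. Let $C_H$ be the identity component of $C\cap H(\mathbb R)$. Put $D=\dim H(\mathbb R)/C_H$, and fix a generator $\mathbf x$ of $\bigwedge^D(\mathfrak h/\mathfrak c_H)$.

Let $V$ be the irreducible algebraic representation of $G$ over $\mathbb Q$ for which $\Pi_\infty\otimes V$ has cohomology. It has a non-zero $H$-invariant linear form $\lambda:V\to\mathbb Q$. This follows from interlacing in case (RS), and from [GR, §6] in case (S).

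We use three known facts.

**(F1)** For factorizable $\varphi$, the period $\mathcal P_\chi(\varphi)$ is a non-zero constant times the product of $L(\frac12,\Pi\otimes\chi)$, an archimedean zeta integral, and finitely many normalized non-archimedean zeta integrals. All these integrals are finite at $\frac12$, and each is a non-zero linear form on the local representation. See [Cog] for (RS), and [FJ] and [GR, §3] for (S).

**(F2)** There is a cocycle $\xi\in\operatorname{Hom}_C(\bigwedge^D(\mathfrak g/\mathfrak c),\Pi_\infty\otimes V)$ such that the archimedean zeta integral for $\chi=1$ is non-zero on $\varphi_\infty=(1\otimes\lambda)\xi(\mathbf x)$. This is Sun's non-vanishing theorem: [Sun1] for (RS) and [Sun2] for (S). See also [DJR, §4].

By (F1) and (F2) we can fix $\varphi=\varphi_\infty\otimes\varphi_f$ with $\mathcal P_1(\varphi)\ne0$. Choose a finite set $S\ni3$ and an open subgroup $K=\prod K_\ell\subset G(\widehat{\mathbb Z})$ fixing $\varphi$, with $K_\ell=G(\mathbb Z_\ell)$ for $\ell\notin S$. We also require that $K_3$ is trivial modulo $3$, and that $\eta\circ\nu'$ is trivial on $K\cap H(\mathbb A_f)$.

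Let $M$ be prime to $S$, let $g\in\prod_{\ell\mid M}G(\mathbb Q_\ell)$, and let $U$ be an open subgroup of $H(\mathbb A_f)\cap gKg^{-1}$. Consider
$$j_g:\ Y_H(U)=H(\mathbb Q)\backslash H(\mathbb A)/C_HU\ \longrightarrow\ Y_G=G(\mathbb Q)\backslash G(\mathbb A)/CK,\qquad h\mapsto hg .$$
By the condition at $3$ the rational groups act freely, so both spaces are manifolds. The element $\mathbf x$ defines an $H(\mathbb R)$-invariant volume form on $H(\mathbb R)/C_H$, which orients $Y_H(U)$.

**(F3)** The closed $V_{\mathbb C}$-valued form $\omega$ on $Y_G$ attached to $\xi\otimes\varphi_f$ is rapidly decreasing, and so defines a compactly supported class $[\omega]$ [Bor]. The map $j_g$ is proper. For a component $Z$ of $Y_H(U)$, the pairing of $\lambda j_g^*[\omega]$ with the fundamental class of $Z$ is $\int_Z\lambda j_g^*\omega$. This is the usual cohomological interpretation of the periods [KMS, GR, DJR].

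### 3.2. Integrality

**Lemma 3.2.** *There is a finitely generated subgroup $\Omega\subset\mathbb C$ with the following property. For all $M,g,U,Z$ as above,*
$$\frac1{\operatorname{vol}(U)}\int_{\widetilde Z}\varphi(hg)\,dh\in\Omega[1/M],$$
*where $\widetilde Z$ is the preimage of $Z$ in $AH(\mathbb Q)\backslash H(\mathbb A)$.*

*Proof.* Since $\lambda$ is $H$-invariant, $\lambda j_g^*\omega$ is $\varphi(hg)$ times the volume form. Normalize the archimedean measure accordingly, once and for all. The displayed quantity is then $\int_Z\lambda j_g^*\omega$.

Choose a $G(\widehat{\mathbb Z})$-stable lattice $\widehat V\subset V\otimes\mathbb A_f$ with $\lambda(\widehat V)\subset\widehat{\mathbb Z}$. The lattices $V\cap x_f\widehat V$, for $x\in G(\mathbb A)$, form a local system $\mathcal V$ of free $\mathbb Z$-modules on $Y_G$. Write $[\omega]$ as a finite sum $\sum\Omega_ic_i$ with $\Omega_i\in\mathbb C$ and $c_i\in H_c^D(Y_G,\mathcal V)$. Put $\Omega=\sum\mathbb Z\Omega_i$.

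At the point $hg$ we have
$$\lambda(V\cap h_fg\widehat V)\subset\mathbb Q\cap\lambda(g\widehat V)\subset\mathbb Z[1/M].$$
So $\lambda j_g^*c_i$ lies in $H^D_c(Y_H(U),\mathbb Z[1/M])$. Its pairing with $Z$ lies in $\mathbb Z[1/M]$. Now apply (F3). ∎

*Proof of Theorem 3.1.* For $g=(g_\ell)_{\ell\mid M}$, let $U^1_g\subset H(\mathbb A_f)$ have components $U^1_{g_\ell}$ at $\ell\mid M$ and $K_\ell\cap H(\mathbb Q_\ell)$ elsewhere. Then $\nu(U^1_g)$ has trivial image in $\Gamma_M$. Define
$$\Theta_g=\frac1{\operatorname{vol}(U_g^1)}\int_{AH(\mathbb Q)\backslash H(\mathbb A)}\varphi(hg)\,\eta(\nu'(h))^{-1}\,[\nu(h)]\,dh\ \in\mathbb C[\Gamma_M].$$
The factor $\eta(\nu'(h))^{-1}[\nu(h)]$ is constant on each component of $Y_H(U_g^1)$. By Lemma 3.2, the coefficients of $\Theta_g$ lie in $\mathbb Z[\eta]\cdot\Omega[1/M]$. By Proposition 2.1, so do those of
$$\widetilde\theta_M=\sum_{g=(g_\ell)_{\ell\mid M}}\ \prod_{\ell\mid M}b_{g_\ell}\big(\sigma_\ell,\eta_\ell(\ell)^{-1}\big)\ \Theta_g .$$
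Here each $g_\ell$ runs over the chosen double coset representatives.

For a character $\chi$ of $\Gamma_M$ we have $\chi(\Theta_g)=\mathcal P_\chi(g\varphi)/\operatorname{vol}(U^1_g)$. So $\widetilde\theta_1\ne0$, and (F1) gives property 3.

Next view $\chi$ as a character of $\Gamma_{M\ell}$. Apply (3) to the sum over $g_\ell$, with $z=\chi(\sigma_\ell)$ and $u=\eta_\ell(\ell)^{-1}$. This gives
$$\chi(\widetilde\theta_{M\ell})=P_\ell(\chi(\sigma_\ell))\,\chi(\widetilde\theta_M).$$
As $\chi$ is arbitrary, property 2 holds for the $\widetilde\theta_M$.

Finally choose a $\overline{\mathbb Q}$-linear map $\mathrm{pr}:\mathbb C\to\overline{\mathbb Q}$ with $\mathrm{pr}(\widetilde\theta_1)\ne0$. After scaling, $\mathrm{pr}(\Omega)\subset\mathcal O_E$ for a number field $E$, which we take to contain the values of $\eta$ and the coefficients of all $P_\ell$. Put $\theta_M=\mathrm{pr}(\widetilde\theta_M)$, applied coefficientwise. Since $\chi(\theta_M)=\mathrm{pr}(\chi(\widetilde\theta_M))$, all three properties persist. ∎

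## 4. Euler factors of small valuation

Write $G_F$ for the absolute Galois group of $F$, $\mathrm{Fr}_\ell$ for geometric Frobenius, and $\kappa_p$ for the cyclotomic character. Let $\Pi\in\mathcal C$. Apply [BLGGT, Theorem 2.1.1] to each cuspidal factor, and form tensor products, Tate twists and direct sums. We obtain continuous representations $\rho_p:G_{\mathbb Q}\to\mathrm{GL}_N(\overline{\mathbb Z}_p)$ with the following properties.

**(G1)** If $\ell\neq p$ and $\Pi_\ell$ is unramified, then $\rho_p$ is unramified at $\ell$ and $\det(1-z\rho_p(\mathrm{Fr}_\ell))=P_\ell(z)$. The eigenvalues have complex absolute value $\ell^{-1/2}$.

**(G2)** $\rho_p$ is de Rham at $p$, with Hodge–Tate weights bounded independently of $p$. It is crystalline if $\Pi_p$ is unramified.

By Chebotarev's theorem, $\delta(\Pi,p^m)$ is the Haar measure of the open set of $\sigma\in G_{\mathbb Q(\mu_{p^m})}$ for which $\overline\rho_p(\sigma)$ has no eigenvalue $1$. If $\sigma\in G_{\mathbb Q(\mu_p)}$ has this property, so does $\sigma^{p^{m-1}}\in G_{\mathbb Q(\mu_{p^m})}$. Thus, as observed in [FN],
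$$\delta(\Pi,p)>0\ \Longrightarrow\ \delta(\Pi,p^m)>0\ \text{ for all }m.\tag{4}$$

**Proposition 4.1.**

1. *For every $p$ there is $\sigma\in G_{\mathbb Q(\mu_{p^\infty})}$ with $\det(1-\rho_p(\sigma))\neq0$.*
2. *$\delta(\Pi,p)>0$ for all but finitely many $p$.*

The point is that $\rho_p$ has odd weight. The following lemma exploits this using Serre's Frobenius tori.

**Lemma 4.2.** *Let $k\supset\overline{\mathbb Q}$ be an algebraically closed field, $\mathcal D$ a group, and $(\rho,\kappa):\mathcal D\to\mathrm{GL}_N(k)\times k^\times$ a homomorphism. Put $W=\rho\oplus\kappa$ and $W^{a,b}=W^{\otimes a}\otimes(W^\vee)^{\otimes b}$. Assume:*

* *(i) For some $\gamma\in\mathcal D$ and some prime $q$, we have $\kappa(\gamma)=q^{-1}$, and the eigenvalues of $\rho(\gamma)$ are algebraic of complex absolute value $q^{-1/2}$.*
* *(ii) Every one-dimensional subquotient of any $W^{a,b}$ that is trivial on $\ker\kappa$ is an integer power of $\kappa$ times a character of finite order.*

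*Then $\det(1-\rho(\sigma))\ne0$ for some $\sigma\in\ker\kappa$.*

*Proof.* Let $\mathcal G$ and $\mathcal N$ be the Zariski closures of the images of $\mathcal D$ and $\ker\kappa$. Then $\mathcal N$ is normal in $\mathcal G$, and $\mathcal G/\mathcal N$ is commutative.

The group $\mathcal G$ contains the semisimple part $s$ of the image of $\gamma$. In diagonal coordinates, the Zariski closure of $\langle s\rangle$ is cut out by the monomial relations among the entries of $s$. Taking absolute values in (i) shows that each such relation also holds for $w(t)=(t\cdot1_N,t^2)$. So $w(\mathbb G_m)\subset\mathcal G$.

Suppose $w(-1)\notin\mathcal N$. Its image in the commutative group $\mathcal G/\mathcal N$ is semisimple and non-trivial. So some algebraic character $\psi$ of $\mathcal G/\mathcal N$ has $\psi(w(-1))\ne1$. As $W$ is a faithful representation of $\mathcal G$, the character $\psi$ is a subquotient of some $W^{a,b}$. By (ii) and density, $\psi^e=\kappa^{ce}$ on $\mathcal G$ for some integers $c$ and $e\ge1$. Then $\psi(w(t))=t^{2c}$, a contradiction.

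Hence $w(-1)\in\mathcal N$. The function $\det(1-\rho)$ takes the value $2^N$ there, so it cannot vanish on the dense image of $\ker\kappa$. ∎

*Proof of Proposition 4.1.* For part 1, apply the lemma to $(\rho_p,\kappa_p)$. Condition (i) follows from (G1). A character as in (ii) is a Hodge–Tate character of $\mathrm{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)$. By Tate's theorem it is an integer power of $\kappa_p$ up to finite order.

For part 2, suppose that $\delta(\Pi,p)=0$ for infinitely many $p$. Fix an unramified prime $q$ and a non-principal ultrafilter on the set of these primes $p\ne q$. "Almost all" will refer to this ultrafilter.

Let $k$ be the ultraproduct of the fields $\overline{\mathbb F}_p$. It is algebraically closed of characteristic zero, and reduction modulo the chosen places embeds $\overline{\mathbb Q}$ in it. Let $\mathcal D$ be the ultrapower of $G_{\mathbb Q}$, and let $(\rho,\kappa)$ be the ultraproduct of the $(\overline\rho_p,\overline\kappa_p)$. The diagonal element $\mathrm{Fr}_q$ satisfies (i).

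Let $\psi$ be as in (ii), realized on $W'/W''$ with $W''\subset W'\subset W^{a,b}$. By choosing bases, write $W'$ and $W''$ as ultraproducts of subspaces $W_p'$ and $W''_p$. By Łoś's theorem, for almost all $p$ these subspaces are $G_{\mathbb Q}$-stable, and $W'_p/W''_p$ is a character $\psi_p$ of $\mathrm{Gal}(\mathbb Q(\mu_p)/\mathbb Q)$.

By (G2), $\psi_p$ is a subquotient of the reduction of a crystalline representation with Hodge–Tate weights in an interval $[-c_0,c_0]$ independent of $p$. For $p>2c_0+2$, Fontaine–Laffaille theory [FL] shows that inertia at $p$ acts on any one-dimensional $G_{\mathbb Q_p}$-subquotient of such a reduction by $\overline\kappa_p^{\,c}$, with $|c|\le c_0$. As $\mathbb Q(\mu_p)$ is totally ramified at $p$, we get $\psi_p=\overline\kappa_p^{\,c}$. One value of $c$ occurs for almost all $p$. So $\psi=\kappa^c$, and (ii) holds.

The lemma now gives, for almost all $p$, an element of $G_{\mathbb Q(\mu_p)}$ with no eigenvalue $1$ in $\overline\rho_p$. This contradicts $\delta(\Pi,p)=0$. ∎

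**Lemma 4.3.** *Let $\Pi$ be unramified at $\ell\ne p$. Let $\chi$ be a Dirichlet character whose restriction to inertia at $\ell$ has order $r>1$ prime to $p$. Then for every $m$, the density $\delta(\Pi\otimes\chi,p^m)$ is positive and at least $1-N/r$.*

*Proof.* Inertia at $\ell$ lies in $G_{\mathbb Q(\mu_{p^m})}$. Its image under $\overline\rho_p\otimes\chi$ is the group $\mu_r$ of scalar matrices. A non-trivial scalar has no eigenvalue $1$. In each coset of $\mu_r$, at most $N$ elements have eigenvalue $1$. ∎

## 5. Non-vanishing

Let $\Pi\in\mathcal C$ with $L(\frac12,\Pi)\neq0$, and take $E$, $S$ and $\theta_M$ from Theorem 3.1. Let $N_d^B$ count only the characters whose conductor is prime to a given integer $B$. For a prime $p$, let $\mathcal O$ be the completion of $\mathcal O_E$ at $v_p$, with uniformizer $\varpi$. By (G1), $P_\ell\in\mathcal O[z]$ for $\ell\notin S\cup\{p\}$. We write $\phi$ for Euler's function.

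**Proposition 5.1.** *If $\delta=\delta(\Pi,p^m)>0$, then $N^B_{p^m}(\Pi,X)\gg X(\log X)^{\delta-1}$ for every $B$.*

*Proof.* Let $\mathcal L$ be the set of primes $\ell\notin S$ with $\ell\nmid B$, $\ell\equiv1\pmod{p^m}$ and $v_p(P_\ell(1))=0$. It is a Chebotarev set of density $\delta/\phi(p^m)$.

For a squarefree product $M$ of primes in $\mathcal L$, view $\theta_M$ in $\mathcal O[\overline\Gamma_M]$, where
$$\overline\Gamma_M=\Gamma_M/\Gamma_M^{p^m}\cong\prod_{\ell\mid M}\mathbb Z/p^m.$$
This group ring is local, so $P_\ell(\sigma_\ell)$ is a unit in it for every $\ell\in\mathcal L$.

Since $\theta_1\ne0$, there is a largest power of $\varpi$ dividing all these $\theta_M$. Divide by it. Then $\theta_{M_0}\not\equiv0\pmod\varpi$ for some $M_0$.

Let $M>1$ be prime to $M_0$, and let $\chi$ be a character of $\overline\Gamma_M$ that has order $p^m$ on every factor. Apply $\chi$ to the second factor of $\overline\Gamma_{M_0M}=\overline\Gamma_{M_0}\times\overline\Gamma_M$. This turns $\theta_{M_0M}$ into an element of $\mathcal O[\mu_{p^m}][\overline\Gamma_{M_0}]$. Modulo the maximal ideal of $\mathcal O[\mu_{p^m}]$ we have $\chi\equiv1$. So this element reduces to
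$$\prod_{\ell\mid M}P_\ell(\sigma_\ell)\cdot\theta_{M_0}\not\equiv0 .$$
Hence $(\chi'\chi)(\theta_{M_0M})\ne0$ for some character $\chi'$ of $\overline\Gamma_{M_0}$, and then $L(\frac12,\Pi\otimes\chi'\chi)\neq0$.

The character $\chi'\chi$ has order $p^m$ and conductor dividing $M_0M$, and it determines $\chi$. Therefore
$$N^B_{p^m}(\Pi,X)\ \ge\sum_{1<M\le X/M_0}\ \prod_{\ell\mid M}\phi(p^m)\ \gg\ X(\log X)^{\delta-1},$$
where $M$ runs over squarefree products of primes in $\mathcal L$ not dividing $M_0$. The last step is Wirsing's theorem [Wir] together with Chebotarev's theorem. ∎

When $\delta(\Pi,p)=0$, no Euler factor is a unit and this argument fails. Instead we pass to a limit over auxiliary primes, as in Taylor–Wiles patching, and apply Weierstrass preparation to the limit.

**Proposition 5.2.** *For every prime $p$ there is $m_0(p)$ such that $N^B_{p^m}(\Pi,X)\gg X/\log X$ for all $m\ge m_0(p)$ and all $B$.*

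*Proof.* Take $\sigma$ from Proposition 4.1(1), and put $c=v_p(\det(1-\rho_p(\sigma)))<\infty$. For each $k\geq1$, Chebotarev's theorem gives a prime $\ell_k\notin S$ with
$$\ell_k\equiv1\pmod{p^k},\qquad v_p(P_{\ell_k}(1))=c.$$

*Step 1: one character of order $p^m$ with bounded valuation.* Choose a surjection $\Gamma_{\ell_k}\to\mathbb Z/p^k$. Lift the image of $\theta_{\ell_k}$ in
$$\mathcal O[\mathbb Z/p^k]=\mathcal O[[T]]/((1+T)^{p^k}-1)$$
to a power series $F_k\in\mathcal O[[T]]$. The norm relation gives $v_p(F_k(0))=c+v_p(\theta_1)$.

By compactness a subsequence of the $F_k$ converges to some $F\in\mathcal O[[T]]$, and $v_p(F(0))=c+v_p(\theta_1)$. Put $c'=c+v_p(\theta_1)+1$.

By Weierstrass preparation, $F$ is $\varpi^a$ times a unit times a distinguished polynomial, of degree $b$ say. For all large $m$ and $\zeta$ of order $p^m$,
$$v_p(F(\zeta-1))=v_p(\varpi^a)+b/\phi(p^m)\le c'.$$
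Choose $m_0(p)>c+c'$ such that this holds for all $m\ge m_0(p)$, and fix such an $m$.

For large $k$ in the subsequence, $v_p(F_k(\zeta-1))\le c'$ as well. We thus obtain a prime $q=\ell_k\nmid B$ and a character $\chi_1$ of conductor $q$ and order $p^m$ with
$$v_p(\chi_1(\theta_q))\le c' .$$

*Step 2: many characters.* Inertia at $q$ maps onto the image of $\chi_1$, and it is killed by $\rho_p$ and $\kappa_p$. Multiplying $\sigma$ by an inertia element, we may assume $\chi_1(\sigma)=1$. Hence a set of primes $\ell$ of positive density satisfies
$$\ell\notin S,\quad \ell\nmid qB,\quad\ell\equiv1\pmod{p^m},\quad\chi_1(\sigma_\ell)=1,\quad v_p(P_\ell(1))=c .$$

For such $\ell$, apply $\chi_1$ to the factor $\Gamma_q$ of $\Gamma_{q\ell}$, and project $\Gamma_\ell$ onto $\mathbb Z/p^m$. This sends $\theta_{q\ell}$ to an element $\theta'\in\mathcal O[\zeta][\mathbb Z/p^m]$. Its augmentation is $P_\ell(1)\chi_1(\theta_q)$, which has valuation at most $c+c'<m$.

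If every non-trivial character killed $\theta'$, all its coefficients would be equal, and $p^m$ would divide its augmentation. So some $\chi_2$ of conductor $\ell$ and order dividing $p^m$ satisfies $L(\frac12,\Pi\otimes\chi_1\chi_2)\ne0$. The character $\chi_1\chi_2$ has order exactly $p^m$ and conductor $q\ell$. There are $\gg X/\log X$ such primes $\ell\le X/q$. ∎

**Lemma 5.3.** *Let $d=d'd''$ with $d',d''>1$ coprime. Suppose that $N^B_{d'}(\Pi,X)\to\infty$ for every $B$. Then for every $B$ there is $\delta>0$ with $N^B_d(\Pi,X)\gg X(\log X)^{\delta-1}$.*

*Proof.* Choose $\chi'$ of order $d'$ with $L(\frac12,\Pi\otimes\chi')\neq0$ and with conductor prime to $Bd$ and to $S$. Fix a prime $\ell$ dividing this conductor. Write $d''=p_1^{m_1}\cdots p_t^{m_t}$.

Apply Proposition 5.1 successively to $\Pi\otimes\chi'\chi_1\cdots\chi_{i-1}$. Each application gives a character $\chi_i$ of order $p_i^{m_i}$, with conductor prime to $B$ and to all earlier conductors, such that the twisted central value stays non-zero. At each step the required density is positive, by Lemma 4.3 at $\ell$.

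The last step gives $\gg X(\log X)^{\delta-1}$ choices of $\chi_t$. Each product $\chi'\chi_1\cdots\chi_t$ has order $d$. ∎

*Proof of Theorem A.* By Proposition 4.1(2), the set $\Sigma$ of primes $p$ with $\delta(\Pi,p)=0$ is finite. All but finitely many $d$ have an exact prime-power divisor $p^m$ such that either $p\notin\Sigma$, or $p\in\Sigma$ and $m\ge m_0(p)$. In the first case apply (4) and Proposition 5.1. In the second case apply Proposition 5.2. This settles $d=p^m$. For other $d$, conclude by Lemma 5.3 with $d'=p^m$. ∎

*Proof of Theorem B.* In part 1, the element $\mathrm{Fr}_\ell$ shows that $\delta(\Pi,p)>0$. Now use (4), Proposition 5.1 and Lemma 5.3.

The first claim of part 2 is Proposition 4.1(2). For the second, take $p>\max S$ with $v_p(\theta_1)=0$. The conductor $M$ of $\chi$ is a squarefree product of primes congruent to $1$ modulo $p$, so it is prime to $S$. Modulo the maximal ideal of $\overline{\mathbb Z}_p$,
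$$\chi(\theta_M)\equiv\theta_1\prod_{\ell\mid M}P_\ell(1)\not\equiv0 .$$
Theorem 3.1(3) finishes the proof. ∎

*Proof of Corollary C.* For part 1, apply Theorem A to $\Pi_0=\Pi\otimes\chi_0$, with conductors prime to that of $\chi_0$. If such a $\chi$ has order $d$ and $d_0\mid d$, then $\chi_0\chi$ has order $d$.

For part 2, apply Theorem A twice. We obtain characters $\psi_1,\psi_2$ of prime orders $r_1,r_2>N/\epsilon$ with $L(\frac12,\Pi_0\otimes\psi_1\psi_2)\ne0$. We choose their conductors coprime to each other and to the ramified primes of $\Pi_0$. We also arrange that $r_i\nmid\operatorname{cond}\psi_i$ and $r_2>\operatorname{cond}\psi_1$. Pick primes $\ell_i\mid\operatorname{cond}\psi_i$. Then $r_1<\ell_1<r_2<\ell_2$. Put $\psi=\chi_0\psi_1\psi_2$.

Every prime $p$ lies outside $\{r_i,\ell_i\}$ for at least one $i$. By Lemma 4.3,
$$\delta(\Pi\otimes\psi\chi,p^m)>\max(0,1-\epsilon)$$
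for every prime power $p^m$ and every $\chi$ unramified at $\ell_1\ell_2$. Given $d\ge2$, apply Proposition 5.1 successively to its prime-power factors, as in the proof of Lemma 5.3. The last step gives $\gg X/(\log X)^{\epsilon}$ characters of order $d$. ∎
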